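\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\arc}{\mathrm{arc}}

\begin{document}

\title{On the complexity of envy-free division:\\ near-cubic protocols by trial and error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2014 Ivanyos, Kulkarni, Qiao, Santha and Sundaram showed how to solve a hidden constraint satisfaction problem by maintaining, for each constraint, the union of the possibilities that no error has yet excluded. We take a similar trial and error view of exact envy-free division in the Robertson--Webb model. We prove a \emph{transfer theorem}: if an assignment problem can be made envy-free with small payments, then it can be made exactly envy-free, with few queries, by distributing a cake whose valuations are hidden. As an application we get a randomized protocol which divides an entire cake, or an entire chore, among $n$ agents without envy. The protocol never errs, and it makes $O(n^3\log^2 n)$ queries, in expectation and with probability $1-e^{-\Omega(n)}$. The best previous bounds known to us are $O(n^7\log n)$ for cakes, by a deterministic protocol, and $O(n^{12}\log n)$ in expectation for chores.
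\end{abstract}

\section{Introduction}\label{sec:intro}

In \cite{IKQSS14}, Ivanyos, Kulkarni, Qiao, Santha and Sundaram gave a general method for the \emph{trial and error} model of \cite{BCZ13}, where the constraints of an instance are hidden and are learned about only through failed proposals. Every constraint is replaced by the union of the relations it might still be. The resulting explicit instance is solved, and its solution is tried. An error shrinks one of the unions, so a suitable notion of dimension bounds the number of trials.

In this paper we take a trial and error view of a problem which is not considered in \cite{IKQSS14}, the query complexity of \emph{envy-free division}. An interval has to be divided completely among $n$ agents, so that nobody prefers the share of another agent to her own. The interval is a \emph{cake} if the agents want more of it, and a \emph{chore} if they want less. The valuations are accessible only through the queries of Robertson and Webb \cite{RW98}.

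Brams and Taylor \cite{BT95} gave a finite protocol for cakes, and Aziz and Mackenzie \cite{AM16} gave the first bounded one, with a tower of exponentials as its bound. Recent progress has been fast. Ye and Bai \cite{YB26} obtained $n^{O(1)}2^n$ queries. Mackenzie and Suzuki \cite{MS26} gave a randomized protocol with $\widetilde O(n^{30})$ expected queries, and Farhadi and Hajiaghayi \cite{FH26} reached $O(n^{12}\log n)$ expected queries for both cakes and chores. Aziz \cite{Azi26} gave a deterministic protocol for cakes with $O(n^7\log n)$ queries. The lower bound of Procaccia \cite{Pro09} is $\Omega(n^2)$. We lower the exponent in the upper bound to three.

\paragraph{The framework.}
We build $n$ bundles without deciding who will own them. The part of the cake that is not yet in a bundle is the \emph{residue}. The constraint of an agent is that she must get a bundle which she likes best in the end. We do not know which bundle this will be, so we keep all the bundles that are still candidates. These unions form a bipartite graph $G$ between agents and bundles. An edge can be deleted once its bundle trails another one, in the eyes of the agent, by the value of the whole residue.

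If the residue were money, which everybody values alike, we would face an ordinary assignment problem with payments. This is our explicit problem. We call an instance \emph{funded} if payments much smaller than the residue suffice to remove all envy.

\begin{example}\label{ex:two}
Take two agents and two bundles, with a residue worth $1$ to both agents. Agent 1 is indifferent between the bundles, and agent 2 prefers the second one by a tiny amount $\gamma$. After a payment of $\gamma/2$ to the first bundle, each agent strictly prefers a different bundle. However, no edge can be deleted until the residue is of order $\gamma$. Repeated halving takes about $\log(1/\gamma)$ steps to get there, which is not bounded in terms of $n$.
\end{example}

A \emph{trial} pretends that the residue is money, and makes the payments with randomly placed intervals. Let $d$ be the typical amount by which the agents disagree about two random intervals that agent 1 finds equal. A linearity test shows that random intervals then behave like money up to an additive error $O(d)$, whatever the size of the payment. So the trial can distribute everything except a residue of value $n^{O(1)}d$, however small $d$ is. The same disagreements supply the \emph{errors}: exchanging such intervals between bundles breaks ties by about $d$.

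\vskip 0.3em
\noindent{\bf Example~\ref{ex:two} continued.}
If $d=0$, the payment is made exactly and the trial succeeds. Otherwise take two intervals which are equal for agent 1 and differ by $d$ for agent 2, and put one into each bundle. For at least one of the two placements, the agents disagree by at least $d$ about the difference between the bundles. The new residue is of order $d$, so a constant number of halvings now deletes two edges.
\vskip 0.3em

Counting deleted edges would bound the number of trials by about $n^2$. We count instead certain sparse spanning subgraphs of $G$, which we call \emph{skeletons}. There are $n^{O(n)}$ of them, and a trial destroys each one with constant probability. Hence $O(n\log n)$ trials suffice. The remaining expense is the halving, which needs an accurate division of the residue. We make its cost proportional to the number of agents that it finds to be mutually distinguishable, and we use these agents to break $G$ into as many components.

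\vskip 0.3em
\noindent{\bf Transfer Theorem (informal statement)}
\emph{Every funded instance with $n$ agents can be solved exactly, with the hidden residue in place of money, using $O(n^3\log^2 n)$ expected queries.}

\paragraph{Applications of the transfer theorem.}
Empty bundles need no payments, so the theorem gives a complete envy-free division of a cake with $O(n^3\log^2 n)$ expected queries. The proof is symmetric in the direction of the preferences, and it gives the same bound for chores (Theorem~\ref{thm:main}). This does not determine the query complexity: a factor $n\log^2 n$ separates it from the bound of \cite{Pro09}. Also, the proof needs randomness, so it gives no new bound for deterministic protocols.

\paragraph{Comparisons with earlier work.}
From \cite{IKQSS14} we take the trial and error viewpoint. Our sets of candidates resemble their unions, and both papers have a loop that solves an explicit instance and tries the solution, and use a dimension to bound the number of errors. Their theorems concern finite sets of relations, and we do not invoke them. Counting surviving candidates rather than the length of a chain is in the spirit of the halving algorithm \cite{Lit88}.

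Our rule for deleting edges is the domination of \cite{AM16}, applied to bundles instead of agents. It also resembles the fixing of variables in \cite{Tar85}. Graphs of nearly best pieces, their strong connectivity, and compensation by small additions of cake appear in \cite{YB26}. Randomized compensation is used in \cite{MS26,FH26}.

We also adapt several standard tools, and prove the versions we need. Lemma~\ref{lem:pay} is the longest path construction of envy-free payments \cite{Ara95,HS19}. Lemma~\ref{lem:divide} builds on the iterated rounding of Alon and Graur \cite{AG21}. The perturbation in Section~\ref{sec:refine} is an isolation argument \cite{MVV87}. Lemma~\ref{lem:linear} combines self-correction \cite{BLR93,GLRSW91} with the stability of additive functions \cite{Hye41}. Our contributions are the use of a linearity test to jump between scales, the count of skeletons, and the charging of accurate divisions to new components.

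\vskip 0.3em
\noindent{\bf Organization.}
Section~\ref{sec:prelims} sets up the model. Section~\ref{sec:transfer} states the transfer theorem and derives it from two propositions, which are proved in Sections~\ref{sec:refine} and~\ref{sec:trial}. Section~\ref{sec:apps} treats cakes and chores.

\section{Preliminaries}\label{sec:prelims}

We write $[m]=\{1,\dots,m\}$, and $\|\cdot\|$ denotes the largest absolute value of an entry. Until Section~\ref{sec:apps} we speak about cakes only.

\subsection{The model of envy-free division}

Agent $i\in[n]$ has a nonatomic probability measure $\mu_i$ on $[0,1]$. A \emph{piece} is a finite union of intervals. An \emph{envy-free division} is a partition of $[0,1]$ into pieces $X_1,\dots,X_n$ such that $\mu_i(X_i)\ge\mu_i(X_k)$ for all $i,k$. An \emph{evaluation query} returns $\mu_i([x,y])$. A \emph{cut query}, given $x$ and $0\le\alpha\le\mu_i([x,1])$, returns some $y$ with $\mu_i([x,y])=\alpha$.

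Whenever a point $y$ becomes an endpoint of a piece, every agent concerned evaluates $[0,y]$. Thus the values of all the pieces we handle are known. Given such pieces laid end to end, an agent can mark a prefix of prescribed value with one cut query, since we know which interval must contain the mark. With $m$ agents concerned, a mark therefore costs one query, and turning it into an endpoint costs $m$ more.

\subsection{Assignment problems with a hidden residue}

\paragraph{Tables and payments.}
Let $G$ be a bipartite graph between $m$ agents and $m$ bundles. A \emph{table} $c$ assigns a real number $c_{ik}$ to every edge $(i,k)$. The \emph{regret} of this edge in $c$ is
\[
\max_{l:\,(i,l)\in G}c_{il}-c_{ik}.
\]
For a vector $p\in\R^m$ of \emph{payments}, $c+p$ is the table with entries $c_{ik}+p_k$. We say that $p$ \emph{clears} $c$ if the edges of regret zero in $c+p$ contain a perfect matching. Adding a constant to all payments does not affect this.

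Once a perfect matching is fixed, we give each bundle the name of its agent. The graph then becomes a digraph, with an arc $i\to k$ for each edge $(i,k)$ with $i\ne k$.

\begin{lemma}\label{lem:pay}
If the edges of some perfect matching have regret at most $\gamma$ in $c$, then $c$ is cleared by a vector $p$ with $\|p\|\le m\gamma$.
\end{lemma}

\begin{proof}
Fix a perfect matching of maximum weight. It minimizes the total regret, so its total regret is at most $m\gamma$. Give the arc $i\to k$ the length $c_{ik}-c_{ii}$, which is at most the regret of $(i,i)$. By maximality no directed cycle has positive length. Let $p_i$ be the greatest length of a path starting at $i$, the empty path included. Then $0\le p_i\le m\gamma$, and $p_i\ge c_{ik}-c_{ii}+p_k$ for every arc.
\end{proof}

\paragraph{The instances.}
An \emph{instance} of size $m$ is a triple $(G,b,R)$. Here $G$ is a graph as above, $b$ is a table, and the \emph{residue} $R$ is a piece of positive value for each of the $m$ agents. In the context of an instance we always write
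\[
\nu_i=\mu_i/\mu_i(R)\qquad\text{and}\qquad M=1000m.
\]
A \emph{solution} is a partition $R_1,\dots,R_m$ of $R$, together with a perfect matching whose edges have regret zero in the table $b_{ik}+\nu_i(R_k)$. The instance is \emph{funded} if some $p$ with $\|p\|\le M^{-2}$ clears $b$.

A \emph{witness} of order $s$ and resolution $\beta$ consists of a partition of $R$ into at most $m^2$ pieces, called cells, and of $s$ agents, such that any two of these agents $i,i'$ satisfy $|\nu_i(X)-\nu_{i'}(X)|\ge\beta$ for some cell $X$. A witness of order $1$ is always at hand.

\paragraph{Creating new instances from old ones.}
Let $G_1,\dots,G_r$ be subgraphs of $G$ which partition its vertices, each with a perfect matching. Partition $R$ into pieces $R_1,\dots,R_m$ for the bundles and new residues $R'_1,\dots,R'_r$, where $R'_a$ has positive value for the agents of $G_a$. Put $c_{ik}=b_{ik}+\nu_i(R_k)$. Suppose that for every omitted edge $(i,k)$ there is a retained edge $(i,l)$ with
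\begin{equation}\label{eq:delete}
c_{il}-c_{ik}\ \ge\ \nu_i(R'_1\cup\dots\cup R'_r).
\end{equation}
Then we say that the instance \emph{reduces} to the $r$ instances with graphs $G_a$, tables $c_{ik}/\nu_i(R'_a)$ and residues $R'_a$. Any solutions of these instances together solve the original one, because by \eqref{eq:delete} bundle $k$ can never overtake bundle $l$ for agent $i$.

\paragraph{The dimension.}
A graph is \emph{elementary} if it has a perfect matching whose digraph is strongly connected. Strong connectivity means that every nonempty proper set of agents has more neighbours than members, so it does not depend on the matching. An instance is elementary if its graph is.

A \emph{skeleton} of an elementary graph $G$ is a spanning elementary subgraph with at most $3m-2$ edges. One exists: take a perfect matching, an in-tree and an out-tree. We define $\dim(G)$ as the natural logarithm of the number of skeletons. Thus $0\le\dim(G)\le 3m\ln(m^2+1)$.

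\begin{lemma}\label{lem:dim}
If elementary subgraphs $G_1,\dots,G_r$ partition the vertices of an elementary graph $G$, then $\sum_a\dim(G_a)\le\dim(G)$.
\end{lemma}

\begin{proof}
Choose a skeleton of each $G_a$. Together they have at most $3m-2r$ edges and contain a perfect matching of $G$. Contract each $G_a$ in the corresponding digraph of $G$, and take an in-tree and an out-tree of the result with a common root. Adding these at most $2r-2$ edges gives a skeleton of $G$. The added edges join different parts, so this skeleton determines the chosen ones.
\end{proof}

\subsection{Discussion on the model}

We count only queries. A protocol may compute with real numbers and draw uniform random reals, as in \cite{FH26}. The valuations are arbitrary, but they are fixed before the random choices are made. We assume neither densities nor strict positivity, and an agent may give any valid answer to a cut query. All the computations that we need between queries are matchings, longest paths, linear algebra and sampling.

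\section{A Transfer Theorem for Hidden Residues}\label{sec:transfer}

In this section we state the transfer theorem and reduce its proof to two propositions.

\begin{theorem}\label{thm:transfer}
There is a randomized protocol which solves every funded instance of size $n\ge2$. It terminates with probability one, and its output is always a solution. It makes $O(n^3\log^2n)$ queries in expectation, and also with probability at least $1-e^{-n/2}$.
\end{theorem}

The first proposition shrinks the residue by a moderate factor, deletes edges, and separates agents who are known to disagree.

\begin{proposition}[Refinement]\label{prop:refine}
Let $(G,b,R)$ be a funded instance of size $m\ge2$, given with a witness of order $s\in\{1,2\}$ and resolution $M^{-13}$.\\
(a) It can be reduced to some number $r\ge s$ of funded elementary instances with $O(rm^2\log^2m)$ queries.\\
(b) If this results in $r=1$, then only $O(m^2\log m)$ queries are made, and there is $p$ with $\|p\|\le M^{-2}$ such that every retained edge has regret at most $M^{-10}$ in $b+p$.
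\end{proposition}

The second proposition describes a \emph{round}, which is a trial followed by a refinement. A skeleton \emph{survives} a round if the round returns a single unsolved instance whose graph contains it.

\begin{proposition}[Round]\label{prop:round}
There is a randomized procedure which, given a funded elementary instance of size $m\ge2$, solves it or reduces it to funded elementary instances. It makes $O(m^2)$ queries, followed by at most one refinement of an instance of size $m$. Every skeleton survives with probability at most $5/6$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
The protocol keeps a list of funded elementary instances.
\begin{itemize}
\item[] {\it Initialization.} Refine the input with a witness of order $1$, and list the resulting instances.
\item[] {\it Loop.} While the list is not empty, remove an instance from it.
\begin{itemize}
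\item If its size is $1$, give its residue to its only bundle.
\item Otherwise run a round on it, and add the instances returned, if any, to the list.
\end{itemize}
\end{itemize}
Every step solves or reduces an instance, so the output is correct.

We next bound the number of rounds. Call a round \emph{productive} if at most a fraction $11/12$ of the skeletons survive. By Markov's inequality, each round is productive with probability at least $1/11$, whatever happened before. At most $2n$ rounds solve an instance or return several instances. By Lemma~\ref{lem:dim} the total dimension of the listed instances never increases, and every other productive round lowers it by at least $\ln(12/11)$. Hence the number of productive rounds is at most an integer $B=O(n\log n)$, and we may take $B\ge2n$. The expected number of rounds is at most $11B$. By the Chernoff bound there are more than $22B$ rounds with probability at most $e^{-B/4}\le e^{-n/2}$.

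A round which returns at most one instance costs $O(n^2\log n)$ queries. A round which returns $r\ge2$ instances costs $O(rn^2\log^2n)$ queries. Each of these rounds splits a set of agents into $r$ parts, so their values of $r$ sum to at most $2n$. Both kinds of rounds, as well as the initialization, therefore cost $O(n^3\log^2n)$ queries in total.
\end{proof}

\section{Refining an Instance}\label{sec:refine}

In this section we prove Proposition~\ref{prop:refine}. We first show that a fractional division of the residue can be carried out cheaply, unless many agents disagree.

\begin{lemma}\label{lem:divide}
Let $R$ be partitioned into at most $m^2$ cells, and let $K\le 2m$. For every cell $X$, let $x_{X1},\dots,x_{XK}\ge0$ have sum $1$. Let $s\in[m]$, $0<\eta<1$ and $T=\lceil\log_2(2m/\eta)\rceil$. With $O(sm^2T)$ queries one can find either a witness of order $2s$ and resolution $\eta'=\eta/(2M^2T)$, or a partition $R_1,\dots,R_K$ of $R$ such that
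\[
\Big|\nu_i(R_k)-\sum_X x_{Xk}\,\nu_i(X)\Big|\le\eta\qquad\text{for all } i,k.
\]
\end{lemma}

\begin{proof}
We call $\sum_Xx_{Xk}\nu_i(X)$ the planned value of part $k$ for agent $i$. A cell is \emph{open} if at least two of its fractions are positive. The \emph{mass} of a piece $X$ is $\sum_i\nu_i(X)$. Let $V$ be the total mass of the open cells, so that initially $V\le m$. We repeat the following three steps $T$ times, or until $V=0$.

\emph{Subdividing.} Lay the open cells end to end and put $\delta=V/(16sm^2)$. Each agent marks the points where her cumulative value reaches $\delta,2\delta,\dots$. There are at most $16sm^2$ marks. Sort them, and cut at every $m$th one. Each resulting stretch has at most $m-1$ marks in its interior, and an agent with $j$ marks there values it at most $(j+1)\delta$. So every open cell now has mass at most $2m\delta=V/(8sm)$. The new cells inherit their fractions, which preserves all planned values. This step costs $O(sm^2)$ queries and adds at most $16sm$ cells.

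\emph{Choosing representatives.} Take a maximal set of agents, any two of whom differ by at least $\eta'$ on some open cell. If it has at least $2s$ members, keep one distinguishing cell for each pair, merge the rest of $R$ into one cell, and return this witness. Otherwise we have fewer than $2s$ representatives, and every agent is within $\eta'$ of one representative on all open cells.

\emph{Rounding.} Consider the nonnegative fractions on the open cells which sum to $1$ on each cell and preserve the planned values of the representatives. The latter condition consists of at most $2sK\le4sm$ equations. At a vertex of this polytope, the number of positive fractions exceeds the number of cells by at most $4sm$. We move to a vertex. Then at most $4sm$ cells remain open, and their total mass is at most $V/2$.

There are never more than $20m^2\le M^2$ open cells. Comparing an agent with her representative, we see that one rounding changes each of her planned values by at most $M^2\eta'$. The total change is at most $\eta/2$. In the end $V\le\eta/2$, and we assign the remaining open cells arbitrarily.
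\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:refine}]
We make a sequence of attempts. An attempt starts from a witness of some order $s$ and resolution $\beta\le M^{-13}$. It either reduces the instance to at least $s$ instances, or finds a witness of order $2s$. Put $\theta=\beta M^{-8}$.

\emph{Perturbing the table.} For each cell $X$ of the witness and each bundle $k$ we choose $u_{Xk}\in[0,M^{-3}]$, and we set
\[
c_{ik}=b_{ik}+\sum_Xu_{Xk}\,\nu_i(X).
\]
If $s=1$ we take $u=0$. Suppose that $s\ge2$. For an edge $(i,k)$ that lies in a perfect matching, let $O_{ik}$ be the largest $c$-weight of such a matching. Call two agents \emph{close} if they differ by less than $\beta/m$ on every cell. We choose $u$ so that
\begin{equation}\label{eq:isolate}
|O_{ik}-O_{i'k}|\le m\theta\quad\text{only if $i$ and $i'$ are close.}
\end{equation}
To see that this is possible, draw $u$ uniformly. If $i$ and $i'$ differ by at least $\beta/m$ on $X$, then $O_{ik}-O_{i'k}$ is an affine function of $u_{Xk}$ with slope $\nu_i(X)-\nu_{i'}(X)$. So the triple $(i,i',k)$ violates \eqref{eq:isolate} with probability at most $2m^2M^3\theta/\beta=2m^2M^{-5}$. There are at most $m^3$ triples. No queries are needed for this choice.

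\emph{Finding the components.} Let $p^0$ clear $b$, with $\|p^0\|\le M^{-2}$. Lemma~\ref{lem:pay}, applied to $c+p^0$, gives a vector $p$ which clears $c$ and has $\|p\|\le2M^{-2}$. If $s=1$ we take $p=p^0$. Fix a perfect matching of regret zero in $c+p$. Let $H$ consist of the edges of regret at most $\theta$ in $c+p$. Let $G_1,\dots,G_r$ be the strongly connected components of $H$, numbered so that the arcs of $H$ between them go from smaller to larger indices. These are the subgraphs we retain, and they are elementary.

We claim that $r\ge s$, and may assume $s\ge2$. An arc $i\to k$ inside a component lies on a directed cycle of $H$, and hence in a perfect matching of total regret at most $m\theta$. Therefore $|O_{ik}-O_{kk}|\le m\theta$, and agents $i$ and $k$ are close. It follows that two agents in the same component differ by less than $\beta$ on every cell. The agents of the witness thus lie in different components.

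For a bundle $k$ of $G_a$ put $p'_k=p_k-a\theta/(2m)$. In $c+p'$ the fixed matching still has regret zero, and every omitted edge has regret at least $\theta/(2m)$. Indeed, measured against the agent's own bundle, an edge inside a component is unaffected, an edge of $H$ between components loses at least $\theta/(2m)$, and no edge gains more than $\theta/2$.

\emph{Dividing the residue.} Let $\varepsilon=\theta M^{-2}$ and $\eta=\varepsilon M^{-3}$. We plan to give a fraction $\varepsilon$ of every cell to each of $r$ new residues, and a fraction $u_{Xk}+p'_k+g_X$ of cell $X$ to bundle $k$. Here $g_X$ is chosen so that the fractions of $X$ sum to $1$. All of them are positive, since $|u_{Xk}+p'_k|\le3M^{-2}$. The planned table equals $c+p'$ up to a constant in each row. We apply Lemma~\ref{lem:divide}. If it returns a witness, we start a new attempt on the original instance with that witness.

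Otherwise all planned values are met within $\eta$. Every omitted edge then trails the agent's own bundle by at least $\theta/(2m)-2\eta$. This exceeds $m(\varepsilon+\eta)$, which bounds the total value of the new residues, so \eqref{eq:delete} holds. In the new instances the matching has regrets at most $2\eta/(\varepsilon-\eta)\le4M^{-3}$. By Lemma~\ref{lem:pay} their tables are cleared by payments of norm at most $M^{-2}$. As their sizes are at most $m$, they are funded.

\emph{The cost.} The order doubles with each failed attempt, so at most $\log_2m$ attempts fail. Each failure increases $\log(1/\beta)$ by $O(\log m+\log\log(1/\beta))$. Hence $T=O(\log^2m)$ throughout. The orders of all attempts sum to at most $2r$, and this proves (a). If $r=1$, there was a single attempt, with $s=1$, $c=b$, $p=p^0$ and $T=O(\log m)$. Since $\theta\le M^{-10}$, this proves (b).
\end{proof}

\section{Trials and Their Errors}\label{sec:trial}

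In this section we prove Proposition~\ref{prop:round}. Fix a funded elementary instance $(G,b,R)$ of size $m\ge2$, and put
\[
\tau=M^{-4},\qquad\zeta=M^{-13}.
\]

\subsection{Random arcs as money}

Agent 1 cuts a piece $W\subseteq R$ with $\nu_1(W)=1/(2m)$. We map $W$ to a circle of length $1/(2m)$, sending each point to the $\nu_1$-value of the part of $W$ on its left. Let $\arc(x,t)$ be the preimage of $[x,x+t)$. We call it an arc of \emph{length} $t$, and let $A(x,t)\in\R^m$ be the vector of its values under $\nu_1,\dots,\nu_m$. For the lengths that we use,
\begin{equation}\label{eq:add}
A(x,s)+A(x+s,t)=A(x,s+t).
\end{equation}
Cutting out and evaluating an arc costs $O(m)$ queries. Our starting points $x$ will be uniformly random. The answers to the cut queries are then unique with probability one, since only countably many points of the circle have more than one preimage.

Let $x,y$ be uniform on the circle and let $a$ be uniform in $[0,2\tau]$, all independent. Put $Z=\|A(x,a)-A(y,a)\|$, and let $d^*$ be the least number with $\Pr[Z>d^*]\le0.01$. Then also $\Pr[Z\ge d^*]\ge0.01$.

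\begin{lemma}\label{lem:linear}
There is $\lambda\in\R^m$ such that, for every $t\in[0,\tau]$,
\[
\Pr_x\big[\,\|A(x,t)-t\lambda\|\le20d^*\,\big]\ge0.96.
\]
\end{lemma}

\begin{proof}
Fix $t$, and let $a$ be uniform in $[0,\tau]$. By \eqref{eq:add},
\[
A(x,t)-A(y,t)=\big(A(x-a,a+t)-A(y-a,a+t)\big)-\big(A(x-a,a)-A(y-a,a)\big).
\]
The densities of $a$ and of $a+t$ are at most twice the uniform density on $[0,2\tau]$. So each bracket has norm above $d^*$ with probability at most $0.02$. By averaging over $y$, there is a vector $g(t)\in[0,1]^m$ with
\[
\Pr_x\big[\,\|A(x,t)-g(t)\|>2d^*\,\big]\le0.04.
\]
We apply this to the three terms of \eqref{eq:add}. Some $x$ is good for all three, so $\|g(s)+g(t)-g(s+t)\|\le6d^*$ whenever $s,t\ge0$ and $s+t\le\tau$.

Let $\lambda=g(\tau)/\tau$ and $h(t)=g(t)-t\lambda$, and let $L=\sup_t\|h(t)\|$, which is finite. For $t\le\tau/2$ we have $2\|h(t)\|\le\|h(2t)\|+6d^*$, so $\|h(t)\|\le L/2+3d^*$. For $t>\tau/2$, since $h(\tau)=0$, we have $\|h(t)\|\le\|h(\tau-t)\|+6d^*\le L/2+9d^*$. Hence $L\le18d^*$, and the lemma follows.
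\end{proof}

\subsection{The round}

Let $p$ clear $b$, shifted so that $\sum_kp_k=0$ and $\|p\|\le2M^{-2}$. Bundle 1 will hold most of $W$ and pay about $\tau/2$ to every other bundle. To account for this, put $e_k=\tau/2$ for $k\ge2$, and $e_1=-(m-1)\tau/2$.

A piece $X$ is \emph{disputed} if $|\nu_i(X)-\nu_1(X)|\ge\zeta$ for some $i$. If a test below finds a disputed piece, then $X$ and $R\setminus X$ give a witness of order $2$. In that case we discard the trial, and end the round by refining the original instance with this witness. To \emph{give up} means to return the original instance unchanged.

\begin{enumerate}
\item \emph{Sampling.} For $j\in[M]$, independently draw arcs $P_j=\arc(x_j,a_j)$ and $Q_j=\arc(y_j,a_j)$ as in the definition of $Z$. Let $Z_j=\|A(x_j,a_j)-A(y_j,a_j)\|$, and let $d$ be the $m$th largest of the $Z_j$. Pair $j$ is \emph{large} if $Z_j>M^3d$, and \emph{small} otherwise. Draw one more random arc, of length $\tau$, and let $\tau\rho$ be its vector of values. Test whether any of these arcs is disputed. If none is, but two of the $2M$ paired arcs overlap, give up.

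\item \emph{Placing.} For each $j$ choose bundles $k_j$ and $l_j$ independently and uniformly. Put $P_j$ into $k_j$ and $Q_j$ into $l_j$, and put the rest of $W$ into bundle 1. Agent 1 distributes $R\setminus W$ so that bundle $k$ receives total $\nu_1$-value $1/m+p_k-e_k$. This is possible because these numbers exceed $1/(2m)$ and sum to $1$. Then, for each large pair, toss a fair coin to decide whether $P_j$ and $Q_j$ change places. Let $Y_k$ be what bundle $k$ now holds of $R$. Test whether any $Y_k$ is disputed.

\item \emph{Solving the explicit problem.} Put $t_0=M^8d$ and
\[
c_{ik}=\big(b_{ik}+\nu_i(Y_k)\big)/\rho_i.
\]
Compute $t=(t_1,\dots,t_m)$ which clears $c$, such that $\sum_{k=1}^mt_k=-t_0$ and $t_2,\dots,t_m\in[0,\tau]$.

\item \emph{Paying.} For $k=0,2,3,\dots,m$, draw random arcs of length $t_k$ until one has its vector of values within $40d$ of $t_k\rho$, and accept that arc. Give up if this needs more than $M$ draws in total, or if an accepted arc overlaps another accepted arc or a paired arc. Otherwise, for $k\ge2$, move the accepted arc from bundle 1 to bundle $k$. Remove the accepted arc of length $t_0$ from bundle 1, and call it $R'$.

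\item \emph{Finishing.} For each small pair, toss a fair coin to decide whether $P_j$ and $Q_j$ change places. If $d=0$, output the resulting partition with a perfect matching of regret zero. Otherwise form the instance $(G,b',R')$ determined by the resulting partition, and refine it with a witness of order $1$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
The trial creates $O(m)$ endpoints, so it costs $O(m^2)$ queries. We first show that the round is well defined and correct, and then bound the probability of survival.

\emph{Step 3 is possible.} As no tested piece is disputed, we have $|\rho_i-1|\le\zeta/\tau\le1/2$ and $d\le2\zeta$. In particular $t_0\le2M^{-5}\le\tau$. Moreover,
\[
\big|\rho_i(c_{ik}+e_k)-(b_{ik}+p_k+1/m)\big|\le\zeta+|\rho_i-1|\,|e_k|\le m\zeta.
\]
Thus a perfect matching has regrets at most $4m\zeta$ in $c+e$. By Lemma~\ref{lem:pay}, some $q$ with $\|q\|\le4m^2\zeta$ clears $c+e$. We shift $q$ so that its sum is $-t_0$. Then $\|q\|\le8m^2\zeta+t_0<\tau/2$, and $t=e+q$ is as required.

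\emph{The output is correct.} Let $R_k$ be what bundle $k$ holds of $R$ after the coins of Step 5, and put $f_{ik}=(b_{ik}+\nu_i(R_k))/\rho_i$. Let $\tilde c$ be the table obtained from $c$ by making only the exchanges of Step 5. Step 4 moves at most $m$ arcs into or out of any bundle, and there are at most $M$ small pairs. Therefore
\begin{equation}\label{eq:err}
\|f-(\tilde c+t)\|\le80md\qquad\text{and}\qquad\|\tilde c-c\|\le2M^4d.
\end{equation}
If $d=0$, then $R'$ is empty and $f=c+t$, so the instance is solved. If $d>0$, then
\begin{equation}\label{eq:scale}
f_{ik}=t_0\kappa_i\,b'_{ik},\qquad\text{where}\quad\kappa_i=\frac{\nu_i(R')}{\rho_it_0}\quad\text{satisfies}\quad|\kappa_i-1|\le80M^{-8}.
\end{equation}
By \eqref{eq:err} a perfect matching has regrets at most $6M^4d$ in $f$, and hence at most $12M^{-4}$ in $b'$. By Lemma~\ref{lem:pay} the instance $(G,b',R')$ is funded, so it can be refined.

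\emph{Giving up is unlikely.} The number of indices $j$ with $Z_j\ge d^*$ dominates a binomial variable of mean $10m$ and variance at most $10m$. By Chebyshev's inequality, $\Pr[d<d^*]\le10m/(9m)^2<0.07$. By Lemma~\ref{lem:linear}, $\|\tau\rho-\tau\lambda\|>20d^*$ has probability at most $0.04$. If neither event occurs, the same lemma shows that every draw of Step 4 is accepted with probability at least $0.96$. By Markov's inequality, more than $M$ draws are then needed with probability below $0.01$.

At most $3M$ arcs are drawn for pairs and payments, and two given ones overlap with probability at most $4\tau\cdot2m$. So some overlap occurs with probability below $0.01$. Altogether we give up with probability at most $0.13$.

\emph{Cycles in a surviving skeleton have small weight.} Fix a skeleton $S$. For the rest of the proof, name the bundles according to a perfect matching of $S$, so that $S$ is a strongly connected digraph. For a simple directed cycle $C$ of $S$ and a table $z$, let
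\[
w_C(z)=\sum_{(i\to k)\in C}(z_{ik}-z_{ii}).
\]
This is linear in $z$, and payments do not change it.

A disputed piece leads to at least two instances. So if $S$ survives and we do not give up, then Step 5 is reached with $d>0$, and Proposition~\ref{prop:refine}(b) applies to $b'$. It gives $|w_C(b')|\le mM^{-10}$, and $|b'_{ik}-b'_{ii}|\le3M^{-2}$ on the edges of $S$. By \eqref{eq:scale}, and then by \eqref{eq:err}, every such cycle $C$ satisfies
\begin{equation}\label{eq:small}
|w_C(f)|\le t_0\cdot241\,mM^{-10}<\frac{d}{8m}
\qquad\text{and}\qquad
|w_C(\tilde c)|\le|w_C(f)|+160m^2d<\frac{M^3d}{8m}.
\end{equation}

\emph{Some coin is likely to affect a cycle.} Condition on an outcome of Step 1 after which the round continues with $d>0$. At least $m$ pairs have $Z_j\ge d$. Consider one of them, and let $v_i=(\nu_i(P_j)-\nu_i(Q_j))/\rho_i$. Then $v_1=0$ and $\|v\|\ge Z_j/2$. A path of $S$ from a largest to a smallest entry of $v$ has a step $i\to k$ with $v_i-v_k\ge Z_j/(2m)$. Extend this step to a simple directed cycle $C_j$ of $S$.

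For a bundle $l$ on $C_j$ with predecessor $i'$, put $\Delta_l=v_{i'}-v_l$. For the other bundles put $\Delta_l=0$. Adding $v$ to column $l$ of a table adds $\Delta_l$ to $w_{C_j}$. Hence exchanging $P_j$ and $Q_j$ changes $w_{C_j}$ by $\pm(\Delta_{k_j}-\Delta_{l_j})$. Call pair $j$ \emph{effective} if
\[
|\Delta_{k_j}-\Delta_{l_j}|\ge Z_j/(4m).
\]
The $\Delta_l$ sum to zero, and one of them is at least $Z_j/(2m)$. So for each value of $l_j$, some value of $k_j$ makes the pair effective. The choices for different pairs are independent. Therefore an effective pair exists with probability at least $1-(1-1/m)^m>0.63$.

\emph{The coin destroys the skeleton.} Condition further on everything that precedes the coins of Step 2, and suppose that pair $j$ is effective. If it is large, consider $\tilde c$, which is now a function of the coins alone. Reversing coin $j$ changes $w_{C_j}(\tilde c)$ by more than $M^3d/(4m)$. So the second part of \eqref{eq:small} holds for at most half of the outcomes of the coins. If pair $j$ is small, its coin is tossed after all payments have been made. Reversing it changes $w_{C_j}(f)$ by at least $d/(4m)$, so the first part of \eqref{eq:small} holds for at most one of its two outcomes.

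We conclude that $S$ survives with probability at most $0.13+(1-0.63/2)<5/6$.
\end{proof}

\section{Cakes and Chores}\label{sec:apps}

We now apply the transfer theorem. For a chore, $\mu_i$ measures cost, and a division is envy-free if $\mu_i(X_i)\le\mu_i(X_k)$ for all $i,k$.

\begin{theorem}\label{thm:main}
For $n\ge2$ agents with arbitrary nonatomic probability measures, there are randomized protocols which find a complete and exactly envy-free division of (a) a cake and (b) a chore. They terminate with probability one and never err. They make $O(n^3\log^2n)$ queries in expectation, and also with probability at least $1-e^{-n/2}$.
\end{theorem}

\begin{proof}
(a) Take the complete bipartite graph, the table $b=0$ and the residue $[0,1]$. This instance is funded by $p=0$, and its solutions are the envy-free divisions. Theorem~\ref{thm:transfer} applies.

(b) Define the regret of $(i,k)$ as $c_{ik}-\min_lc_{il}$ instead. The direction of the preferences was used in three places, which we adjust as follows.
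\begin{itemize}
\item Lemma~\ref{lem:pay} holds for the new regret: apply it to $-c$ and negate the payments.
\item Condition \eqref{eq:delete} becomes $c_{ik}-c_{il}\ge\nu_i(R'_1\cup\dots\cup R'_r)$. It ensures that bundle $l$ never becomes more costly than bundle $k$ for agent $i$.
\item In the proof of Proposition~\ref{prop:refine}, $O_{ik}$ is the smallest weight of a perfect matching through $(i,k)$, and $p'_k=p_k+a\theta/(2m)$.
\end{itemize}
Payments were allowed to have either sign throughout, and all the other estimates are two-sided. Hence Theorem~\ref{thm:transfer} holds for the new regret, and we conclude as in (a).
\end{proof}

\begin{remark}
For cakes the number of queries can also be bounded in the worst case. If the protocol exceeds its high probability bound, stop it and run the deterministic protocol of \cite{Azi26}, which finds a complete envy-free division with $O(n^7\log n)$ queries. This happens with probability at most $e^{-n/2}$, so the expectation remains $O(n^3\log^2n)$.
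\end{remark}

\begin{thebibliography}{GLRSW91}

\bibitem[AG21]{AG21}
Noga Alon and Andrei Graur.
\newblock Efficient splitting of necklaces.
\newblock In {\em ICALP}, 2021.

\bibitem[AM16]{AM16}
Haris Aziz and Simon Mackenzie.
\newblock A discrete and bounded envy-free cake cutting protocol for any number of agents.
\newblock In {\em FOCS}, pages 416--427, 2016.

\bibitem[Ara95]{Ara95}
Enriqueta Aragones.
\newblock A derivation of the money Rawlsian solution.
\newblock {\em Social Choice and Welfare}, 12:267--276, 1995.

\bibitem[Azi26]{Azi26}
Haris Aziz.
\newblock A deterministic polynomial-query protocol for envy-free cake cutting.
\newblock arXiv:2611.30002, 2026.

\bibitem[BCZ13]{BCZ13}
Xiaohui Bei, Ning Chen, and Shengyu Zhang.
\newblock On the complexity of trial and error.
\newblock In {\em STOC}, pages 31--40, 2013.

\bibitem[BLR93]{BLR93}
Manuel Blum, Michael Luby, and Ronitt Rubinfeld.
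\newblock Self-testing/correcting with applications to numerical problems.
\newblock {\em J. Comput. Syst. Sci.}, 47(3):549--595, 1993.

\bibitem[BT95]{BT95}
Steven J. Brams and Alan D. Taylor.
\newblock An envy-free cake division protocol.
\newblock {\em Amer. Math. Monthly}, 102(1):9--18, 1995.

\bibitem[FH26]{FH26}
Alireza Farhadi and MohammadTaghi Hajiaghayi.
\newblock The query complexity of envy-free division: cake, chores, and mixed resources.
\newblock arXiv:2611.11424, 2026.

\bibitem[GLRSW91]{GLRSW91}
Peter Gemmell, Richard Lipton, Ronitt Rubinfeld, Madhu Sudan, and Avi Wigderson.
\newblock Self-testing/correcting for polynomials and for approximate functions.
\newblock In {\em STOC}, 1991.

\bibitem[HS19]{HS19}
Daniel Halpern and Nisarg Shah.
\newblock Fair division with subsidy.
\newblock In {\em SAGT}, pages 374--389, 2019.

\bibitem[Hye41]{Hye41}
Donald H. Hyers.
\newblock On the stability of the linear functional equation.
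\newblock {\em Proc. Natl. Acad. Sci. USA}, 27(4):222--224, 1941.

\bibitem[IKQSS14]{IKQSS14}
G\'abor Ivanyos, Raghav Kulkarni, Youming Qiao, Miklos Santha, and Aarthi Sundaram.
\newblock On the complexity of trial and error for constraint satisfaction problems.
\newblock In {\em ICALP}, pages 663--675, 2014.

\bibitem[Lit88]{Lit88}
Nick Littlestone.
\newblock Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm.
\newblock {\em Machine Learning}, 2:285--318, 1988.

\bibitem[MS26]{MS26}
Simon Mackenzie and Mashbat Suzuki.
\newblock Exact envy-free cake cutting with polynomial expected queries.
\newblock arXiv:2610.28535, 2026.

\bibitem[MVV87]{MVV87}
Ketan Mulmuley, Umesh V. Vazirani, and Vijay V. Vazirani.
\newblock Matching is as easy as matrix inversion.
\newblock {\em Combinatorica}, 7(1):105--113, 1987.

\bibitem[Pro09]{Pro09}
Ariel D. Procaccia.
\newblock Thou shalt covet thy neighbor's cake.
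\newblock In {\em IJCAI}, pages 239--244, 2009.

\bibitem[RW98]{RW98}
Jack Robertson and William Webb.
\newblock {\em Cake-Cutting Algorithms: Be Fair If You Can}.
\newblock A K Peters, 1998.

\bibitem[Tar85]{Tar85}
\'Eva Tardos.
\newblock A strongly polynomial minimum cost circulation algorithm.
\newblock {\em Combinatorica}, 5(3):247--255, 1985.

\bibitem[YB26]{YB26}
Qilin Ye and Yannan Bai.
\newblock Cutting down the tower: single-exponential envy-free cake cutting.
\newblock arXiv:2609.05191, 2026.

\end{thebibliography}

\end{document}
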